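\documentclass[12pt]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cc}{\mathbf c}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hyperuniformity in higher rank]{Spherical transforms of large balls,
hyperuniform point processes on symmetric spaces, and lattice points}
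\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60G55; secondary: 43A90, 22E30, 11K38}
\keywords{Hyperuniformity, number variance, symmetric spaces, spherical
functions, Harish-Chandra series}

\begin{abstract}
An invariant point process is hyperuniform if the variance of the number of
its points in a ball of volume $V$ is $o(V)$. Bj\"orklund and Byl\'ehn showed
that this never happens on a real hyperbolic space. We prove that a Riemannian
symmetric space of the noncompact type carries a hyperuniform point process if
and only if its rank is at least two. In that case a variance
$O(V(\log V)^{-\kappa})$, with $\kappa>0$, is obtained by adding an
arbitrarily small proportion of points to a Poisson process. We also prove
that no invariant point process achieves an exponent $\kappa>1/2$. This gives
a lower bound for the remainder in the lattice point problem in every rank.
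\end{abstract}

\maketitle

\section*{Introduction}

Let $\eta$ be a point process on a homogeneous Riemannian manifold, with
invariant law, and let $B_r$ be a ball of radius $r$ and volume $|B_r|$. The
\emph{number variance} $\Var\eta(B_r)$ measures how evenly the points are
spread. For a Poisson process it is proportional to $|B_r|$. Following
Torquato and Stillinger \cite{TS}, one calls $\eta$ (geometrically)
\emph{hyperuniform} if
\begin{equation}\label{eq:hyp}
\lim_{r\to\infty}\frac{\Var\eta(B_r)}{|B_r|}=0\,.
\end{equation}
Euclidean spaces carry many such processes, for instance the randomly
translated lattices. There the limit is set by Beck's theorem \cite{Beck}:
after averaging over the radius, the number variance is at least of the order
of the area of the sphere $\partial B_r$.

On a hyperbolic space the area of a large sphere is comparable to the volume
that it encloses. Bj\"orklund and Byl\'ehn \cite{BB1} proved the counterpart
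of Beck's theorem on real hyperbolic spaces, and concluded that
(\ref{eq:hyp}) is impossible there. The same holds on regular trees \cite{By}.
For lattice orbits, lower bounds of this kind go back to Phillips and Rudnick
\cite{PR}. The underlying spectral theory was extended in \cite{BB2} to all
commutative spaces. These include the Riemannian symmetric spaces $X$ of the
noncompact type, on each of which spheres and balls have comparable size. One
is thus led to ask whether Beck's bound holds on every such $X$, that is,
whether hyperuniformity is always impossible. We know of no earlier result on
this question in rank greater than one.

Our main result, Theorem \ref{thm:existence}, answers it in the negative. If
$X$ has dimension $d$ and rank $l\geq2$, then there is an invariant point
process $\eta$ on $X$ with
\begin{equation}\label{eq:intro-upper}
\Var\eta(B_r)\leq C\,r^{-\kappa}|B_r|\quad(r\geq1)\,,\qquad
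\kappa=\frac1{64d^2(2d+1)}\,.
\end{equation}
It is obtained by adding to a Poisson process a set of points of arbitrarily
small intensity.

The role of the rank is seen from the Harish-Chandra expansion. The volume of
a large ball is concentrated near the direction of $\rho$, the half sum of the
positive roots; see \cite{Str} and \cite{Kn}. As a consequence, the spherical
transform of the indicator function of the ball concentrates near the Weyl
group orbit of the line $\R\rho$. In rank one this line is the whole tempered
spectrum. In higher rank it is a null set, so large balls detect only a very
small part of the fluctuations of a Poisson process. We cancel this part by
adding a sparse layer of points, then cancel the fluctuations of that layer by
a sparser one, and so on. The layers interact over regions of exponentially
large volume. The interaction is nevertheless controlled with polynomial
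losses, by an inequality of Herz \cite{Herz}.

The article also contains the following results in the opposite direction.
\begin{enumerate}
\item For every invariant point process, the average of $\Var\eta(B_s)$ over
$s\in[r,r+1]$ is at least $c\,r^{-1/2}|B_r|$ for large $r$. In rank one it is
at least $c\,|B_r|$ (Theorem \ref{thm:lower}).
\item Hyperuniform point processes exist on $X$ if and only if $l\geq2$
(Corollary \ref{cor:iff}).
\item For a cocompact torsion-free lattice, the remainder in the lattice point
problem attains the size $r^{-1/4}|B_r|^{1/2}$ (Corollary \ref{cor:lattice}).
\end{enumerate}
In higher rank, the best possible gain over the Poisson variance therefore
lies between two powers of $\log|B_r|$. We do not determine the optimal power.

\section{Notation and preliminaries}

Let $X=G/K$ be a Riemannian symmetric space of the noncompact type, where $G$
is the identity component of its isometry group and $K$ is the stabilizer of a
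point $o$. We write $d$ for the dimension of $X$, $l$ for its rank, $dx$ for
the Riemannian measure and $\operatorname{dist}$ for the distance. The closed
ball of radius $r$ about $o$ is $B_r$, and $\chi_r$ is its indicator function.
The letters $C$ and $c$ stand for positive constants that may change from line
to line, and $f\asymp g$ means $cg\leq f\leq Cg$. The facts on symmetric
spaces recalled below can be found in \cite[Ch.~IV]{He} and \cite{GV}.

\subsection{Geodesic balls}
Let $\fa$ be a Cartan subspace, identified with its dual by the metric. Let
$\Sigma^+$ be a set of positive roots with multiplicities $m_\alpha$, let
$\fa^+$ be the positive chamber, and let $W$ be the Weyl group. The vector
$\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$ belongs to $\fa^+$. We put
$e=\rho/|\rho|$, and decompose each $v\in\fa$ as $v=v^\parallel+v^\perp$ with
$v^\parallel\in\R e$ and $v^\perp\perp e$. The only elements of $W$ that
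preserve $\R e$ are the identity and the longest element $w_0$, for which
$w_0e=-e$.

A function on $X$ is \emph{radial} if it is $K$-invariant. It is then
determined by its values $f(H)=f(\exp H\cdot o)$ on $\overline{\fa^+}$. For a
suitable normalization of $dH$,
\[
\int_Xf\,dx=\int_{\fa^+}f(H)\,\delta(H)\,dH\,,\qquad
\delta(H)=\prod_{\alpha\in\Sigma^+}
\big(e^{\inner\alpha H}-e^{-\inner\alpha H}\big)^{m_\alpha}
\leq e^{2\inner\rho H}\,.
\]
Set $V_r=r^{(l-1)/2}e^{2|\rho|r}$. Laplace's method gives, for $r\geq1$,
\begin{equation}\label{eq:laplace}
\int_{|H|=r}e^{2\inner\rho H}\,dS\asymp V_r\,,\qquad
\int_{|H|=r}|H^\perp|\,e^{2\inner\rho H}\,dS\leq Cr^{1/2}V_r\,,
\end{equation}
where $dS$ is the surface measure on the sphere in $\fa$. In the same way,
$|B_r|\asymp V_r$ and $\frac{d}{dr}|B_r|\asymp V_r$.

\subsection{Spherical functions and the Harish-Chandra series}
For $\la\in\fa_\C$ the spherical function is
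\begin{equation}\label{eq:integral}
\varphi_\la(x)=\int_Ke^{\inner{i\la+\rho}{A(x,k)}}\,dk\,,
\end{equation}
where the horocyclic distance $A(x,k)\in\fa$ satisfies
$|A(x,k)|\leq\operatorname{dist}(o,x)$. One has $\varphi_\la=\varphi_\mu$ if
and only if $\mu\in W\la$. Moreover,
\begin{equation}\label{eq:phi0}
|\varphi_\la(H)|\leq\varphi_0(H)\leq C(1+|H|)^{d-l}e^{-\inner\rho H}\,,
\qquad\la\in\fa\,,\ H\in\overline{\fa^+}\,.
\end{equation}
For regular $\la\in\fa$ and $H\in\fa^+$ we have Harish-Chandra's expansion
$\varphi_\la(H)=\sum_{w\in W}\cc(w\la)\Phi_{w\la}(H)$. Put
$\beta(H)=\min_{\alpha\in\Sigma^+}\inner\alpha H$. The estimates for the
coefficients of the series $\Phi_\la$ in \cite[Ch.~IV, \S5]{He} give
\begin{equation}\label{eq:HC}
\Phi_\la(H)=e^{\inner{i\la-\rho}H}\big(1+O(e^{-\beta(H)})\big)\,,
\qquad\beta(H)\geq1\,,
\end{equation}
uniformly in $\la\in\fa$. For $\la\in\fa$ the $\cc$-function satisfies
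$|\cc(w\la)|=|\cc(\la)|$ and
$|\cc(\la)|^{-2}\leq C(1+|\la|)^{d-l}$. For each fixed $R$ and all large $t$,
\begin{equation}\label{eq:c}
|\cc(\la)|^{-2}\asymp t^{d-l}\qquad\text{if }|\la-te|\leq R\,.
\end{equation}

Suppose that $\varphi_\la$ is positive definite. Then it is bounded, so
$|\Im\la|\leq|\rho|$ by the theorem of Helgason and Johnson \cite{HJ}. It is
also Hermitian, so $\overline\la\in W\la$. Hence
\begin{equation}\label{eq:nontempered}
\text{either $\la\in\fa$, or $\Re\la$ lies on a root hyperplane.}
\end{equation}

\subsection{The spherical transform}
The spherical transform of a radial function $f$ is
$\widehat f(\la)=\int_Xf\varphi_\la\,dx$. The Plancherel and inversion
formulas read
\[
\|f\|_2^2=\int_\fa|\widehat f|^2\,d\nu\,,\qquad
f=\int_\fa\widehat f(\la)\varphi_{-\la}\,d\nu(\la)\,,
\]
where $d\nu$ is a constant multiple of $|\cc(\la)|^{-2}d\la$. By the
Paley--Wiener theorem, the transforms of the smooth radial functions supported
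in $B_R$ are exactly the $W$-invariant Euclidean Fourier transforms of smooth
functions supported in $\{|H|\leq R\}$.

A radial function $k$ defines the $G$-invariant kernel
$k(go,y)=k(g^{-1}y)$. We write $(k*f)(x)=\int_Xk(x,y)f(y)\,dy$. We use this
only for real symmetric kernels and radial $f$, in which case
$\widehat{k*f}=\widehat k\,\widehat f$. If $\widehat k$ is real and even on
$\fa$, then the kernel is real and symmetric.

The next lemma is Herz's inequality \cite{Herz}, now known as property RD
\cite{CPS}.

\begin{Lemma}\label{lemma:Herz}
If $k$ is radial and supported in $B_R$ with $R\geq1$, then
$\sup_{\fa}|\widehat k|\leq CR^d\|k\|_2$.
\end{Lemma}
\begin{proof}
By (\ref{eq:phi0}),
$\int_{B_R}\varphi_0^2\,dx\leq CR^{2(d-l)+l}\leq CR^{2d}$. Apply the
Cauchy--Schwarz inequality to $\int|k|\varphi_0\,dx$.
\end{proof}

We fix an even smooth probability density $p$ on $\fa$, supported in the unit
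ball, which is the convolution square of an even real function. Its Fourier
transform $\psi(\la)=\int e^{i\inner\la v}p(v)\,dv$ is even, and satisfies
$0\leq\psi\leq1$ on $\fa$ and $\psi(\la)\geq\cos1>1/2$ for $|\la|\leq1$.

\subsection{Invariant point processes}
An \emph{invariant point process} is a random locally finite subset $\eta$ of
$X$ whose law is $G$-invariant. We identify $\eta$ with its counting measure
and write $\eta(f)=\sum_{x\in\eta}f(x)$. We always assume that
$\E\,\eta(B_r)^2<\infty$ for all $r$, and that the \emph{intensity} $\iota$,
defined by $\E\,\eta(f)=\iota\int f\,dx$, is positive. The Bochner--Godement
theorem, applied to the covariance of $\eta$, gives the following result.

\begin{Thm}\label{thm:Bartlett}
There is a positive $W$-invariant Radon measure $\sigma$ on the set of
$\la\in\fa_\C$ for which $\varphi_\la$ is positive definite, such that
\[
\Var\eta(f)=\int|\widehat f(\la)|^2\,d\sigma(\la)
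\]
for all bounded measurable radial functions $f$ with compact support.
\end{Thm}
\begin{proof}
See \cite{BB2}, where $\sigma$ is called the Bartlett spectral measure.
\end{proof}

\section{The spherical transform of a ball}

In this section we compare $\widehat\chi_r$ with the Euclidean Fourier
transform
\[
J_r(\la)=\int_\fa g_r(H)e^{i\inner\la H}\,dH\,,\qquad\text{where}\quad
g_r(H)=\mathbf 1_{\{|H|\leq r\}}\,e^{\inner\rho H}\,.
\]

\begin{Prop}\label{prop:asymptotics}
There are $\eps_1>0$ and $r_0\geq2$ such that, for all $r\geq r_0$ and all
regular $\la\in\fa$,
\[
\Big|\widehat\chi_r(\la)-\sum_{w\in W}\cc(w\la)J_r(w\la)\Big|
\leq C\big(1+|\cc(\la)|\big)e^{(|\rho|-\eps_1)r}\,.
\]
\end{Prop}
\begin{proof}
Since $e\in\fa^+$, there is $\eps_0>0$ such that $\beta(H)\geq\eps_0r$ on the
cap
\[
U_r=\{H\in\fa:\ |H|\leq r,\ \inner eH\geq(1-\eps_0)r\}\,.
\]
By (\ref{eq:phi0}), the complement of $U_r$ contributes
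$O(r^de^{(1-\eps_0)|\rho|r})$ to the integral defining $\widehat\chi_r(\la)$.
The same bound holds for its contribution to each $J_r(w\la)$. On $U_r$,
formula (\ref{eq:HC}) gives
\[
\Phi_{w\la}(H)\,\delta(H)=e^{\inner{iw\la+\rho}H}
\big(1+O(e^{-\eps_0r})\big)\,.
\]
Multiply by $\cc(w\la)$, integrate over $U_r$ and sum over $w$.
\end{proof}

\begin{Lemma}\label{lemma:tail}
For $r\geq1$ we have $\int_{|\la|>r}|\widehat\chi_r|^2\,d\nu\leq CV_r/r$.
\end{Lemma}
\begin{proof}
Let $f$ equal $1$ on $B_r$, vanish outside $B_{r+1/r}$, and be an affine
function of $\operatorname{dist}(o,x)$ on the shell in between. The shell has
volume $O(V_r/r)$. Hence $\|f-\chi_r\|_2^2\leq CV_r/r$ and
\[
\int_\fa\big(|\la|^2+|\rho|^2\big)|\widehat f|^2\,d\nu
=\|\nabla f\|_2^2\leq CrV_r\,.
\]
The lemma follows from these two bounds and the Plancherel formula.
\end{proof}

The following theorem says that, in higher rank, a single small kernel almost
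reproduces all sufficiently large balls.

\begin{Thm}\label{thm:kernel}
Suppose that $l\geq2$. For every $T\geq r_0$ there is a smooth real symmetric
radial kernel $k_T$ with the following properties, where $C$ does not depend
on $T$ or $r$.
\begin{enumerate}
\item $k_T$ is supported in the ball of radius $|W|T^{2d}$, and
$0\leq\widehat k_T\leq1$ on $\fa$.
\item $\|k_T\|_2+\|k_T\|_\infty\leq C/T$.
\item $\|\chi_r-k_T*\chi_r\|_2^2\leq CV_r/T$ for all $r\geq T^{4d+2}$.
\end{enumerate}
\end{Thm}
\begin{proof}
Put $\psi_T(\la)=\psi(T^{-1}\la^\parallel+T^{2d}\la^\perp)$. This is the
Fourier transform of a smooth probability density $p_T$, whose support
consists of vectors $v$ with $|v^\parallel|\leq T^{-1}$ and $|v|\leq T^{2d}$.
Define $k_T$ by
\[
\widehat k_T(\la)=1-\prod_{w\in W}\big(1-\psi_T(w\la)\big)\,.
\]
The right-hand side is even and $W$-invariant. It is a polynomial of degree
$|W|$, without constant term, in the functions $\psi_T(w\la)$. So (a) follows
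from the Paley--Wiener theorem. On $\fa$ we have
\begin{equation}\label{eq:khat}
\widehat k_T(\la)\leq\sum_{w\in W}\psi_T(w\la)\,,\qquad
0\leq1-\widehat k_T(\la)\leq\min_{w\in W}\big(1-\psi_T(w\la)\big)\,.
\end{equation}
The first inequality and a linear change of variables give
\[
\int_\fa\widehat k_T\,d\nu\leq C\int_\fa\psi_T(\la)(1+|\la|)^{d-l}\,d\la
\leq C\,T^{d-l+1}\,T^{-2d(l-1)}\leq CT^{-2}\,.
\]
The last step is the only place where we use $l\geq2$. Both $\|k_T\|_2^2$ and
$\|k_T\|_\infty$ are at most this integral, so (b) holds.

The left-hand side of (c) equals
$\int(1-\widehat k_T)^2|\widehat\chi_r|^2\,d\nu$. We apply Lemma
\ref{lemma:tail} for $|\la|>r$, and Proposition \ref{prop:asymptotics} together
with (\ref{eq:khat}) for $|\la|\leq r$. The factors $|\cc(w\la)|^2$ cancel the
Plancherel density, and we obtain the bound
\[
\frac{CV_r}r+Cr^de^{2(|\rho|-\eps_1)r}
+C\int_\fa\big(1-\psi_T(\la)\big)^2|J_r(\la)|^2\,d\la\,.
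\]
The first two terms are $O(V_r/T)$. By the Euclidean Plancherel formula, the
last one is at most $C\|g_r-p_T*g_r\|^2_{L^2(\fa)}$, with the convolution
taken on $\fa$. It therefore suffices to show that
$\|g_r-g_r(\cdot-v)\|^2_{L^2(\fa)}\leq CV_r/T$ for $v$ in the support of
$p_T$.

For $a,b\geq0$ we have $(a-b)^2\leq|a^2-b^2|$. Also, the $L^1$-distance between
a function and its translate by $v$ is at most the total variation of its
derivative along $v$. Hence, by (\ref{eq:laplace}),
\begin{align*}
\|g_r-g_r(\cdot-v)\|^2_{L^2(\fa)}
&\leq2|\inner\rho v|\int_\fa g_r^2\,dH
+\int_{|H|=r}\frac{|\inner vH|}{r}\,e^{2\inner\rho H}\,dS\\
&\leq C\big(|v^\parallel|+r^{-1/2}|v^\perp|\big)V_r\,.
\end{align*}
Since $r^{1/2}\geq T^{2d+1}$, this proves (c).
\end{proof}

Close to the line $\R\rho$, on the other hand, $\widehat\chi_r$ is large in
mean square.

\begin{Prop}\label{prop:meansquare}
Let $l\geq1$ and $R\geq1$. There are $t_1,r_1,c>0$ with the following
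property. Suppose that $r\geq r_1$ and that $\la=\tau e+\la^\perp\in\fa$
satisfies
\[
t_1\leq\tau\leq r\,,\qquad|\la^\perp|\leq R\,,\qquad
r|\la^\perp|^2\leq R^2\tau^2\,.
\]
Then
\[
\int_r^{r+1}|\widehat\chi_s(\la)|^2\,ds
\geq c\,\tau^{-d-1}\,r^{l-1}e^{2|\rho|r}\,.
\]
\end{Prop}
\begin{proof}
For $w\in W$ let $z_w$ be the square root of
$\inner{\rho+iw\la}{\rho+iw\la}=|\rho|^2-|\la|^2+2i\inner\rho{w\la}$ with
$\Re z_w\geq0$. By rotation invariance and analytic continuation,
\begin{equation}\label{eq:Bessel}
J_s(w\la)=b\int_{-s}^s(s^2-u^2)^{(l-1)/2}e^{z_wu}\,du
=b'\Big(\frac s{z_w}\Big)^{l/2}I_{l/2}(sz_w)\,,
\end{equation}
where $b,b'>0$ are constants and $I_{l/2}$ is the modified Bessel function.

As $\tau\to\infty$ we have $\Re z_w\to|\inner\rho{we}|$, uniformly in
$|\la^\perp|\leq R$. This limit is smaller than $|\rho|$ unless
$w\in\{1,w_0\}$. For $t_1$ large, the first formula in (\ref{eq:Bessel}) shows
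that the other terms of Proposition \ref{prop:asymptotics} are
$O(e^{(|\rho|-\eps_2)r})$ for some $\eps_2>0$.

Write $z=z_1$. Then $z_{w_0}=\overline z$, because $w_0\rho=-\rho$. From
$z^2=(|\rho|+i\tau)^2-|\la^\perp|^2$ we get
\[
z=|\rho|+i\tau-\frac{|\la^\perp|^2}{2(|\rho|+i\tau)}
+O\big(|\la^\perp|^4\tau^{-3}\big)\,.
\]
Hence $\Im z=\tau+O(1)$ and
$\Re z=|\rho|+O(|\la^\perp|^2\tau^{-2})=|\rho|+O(1/r)$. Recall that
\[
I_{l/2}(u)=(2\pi u)^{-1/2}e^u\big(1+O(|u|^{-1})+O(e^{-2\Re u})\big)
\]
for large $u$ with $\Re u\geq0$; see \cite[\S7.23]{Wa}. For $s\in[r,r+1]$ it
follows that
\[
\widehat\chi_s(\la)=s^{(l-1)/2}e^{s\Re z}
\big(b_1e^{is\Im z}+b_2e^{-is\Im z}+O(|b_1|/r)\big)\,,
\]
where $b_1,b_2$ do not depend on $s$, and
$|b_1|=|b_2|\asymp|\cc(\la)|\,\tau^{-(l+1)/2}\asymp\tau^{-(d+1)/2}$ by
(\ref{eq:c}). The exponentially small terms have been absorbed in the error,
which is possible because $\tau\leq r$. Finally,
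$e^{s\Re z}\asymp e^{|\rho|r}$, and
\[
\int_r^{r+1}\big|b_1e^{is\Im z}+b_2e^{-is\Im z}\big|^2\,ds
\geq2|b_1|^2\Big(1-\frac1{\Im z}\Big)\geq|b_1|^2
\]
if $t_1$ is large. Taking $r_1$ large completes the proof.
\end{proof}

\section{Hyperuniform point processes}

We begin with two probabilistic lemmas. In this section a \emph{test function}
is a real, bounded, measurable, radial function with compact support.

\begin{Lemma}\label{lemma:finiterange}
Let $(Y(x))_{x\in X}$ be a measurable, square integrable, real random field
with $G$-invariant law. Suppose that $Y(x)$ and $Y(y)$ are uncorrelated when
$\operatorname{dist}(x,y)>R$, where $R\geq1$. Then every test function $f$
satisfies
\[
\Var\int_XfY\,dx\leq CR^{2d}\,\Var Y(o)\,\|f\|_2^2\,.
\]
\end{Lemma}
\begin{proof}
The function $q(x)=\Cov(Y(o),Y(x))$ is a test function supported in $B_R$, and
its kernel is symmetric. Put $S=\sup_\fa|\widehat q|$. Then
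$\Var\int fY\,dx=\int(q*f)f\,dx\leq S\|f\|_2^2$. Taking $f=q$ we find
\[
\|q\|_2^2=\Cov\Big(Y(o),\int_XqY\,dx\Big)
\leq\big(S\Var Y(o)\big)^{1/2}\|q\|_2\,.
\]
Lemma \ref{lemma:Herz} now gives
$S\leq CR^d\|q\|_2\leq CR^d(S\Var Y(o))^{1/2}$, so
$S\leq CR^{2d}\Var Y(o)$.
\end{proof}

Let $g\geq0$ be a test function. A real function $F$ of locally finite
counting measures $\omega$ on $X$ is called \emph{$g$-Lipschitz} if it depends
only on the restriction of $\omega$ to a bounded set, and if
\[
|F(\omega+\delta_x)-F(\omega)|\leq g(x)\qquad\text{for all $\omega$ and $x$.}
\]
The following concentration inequality is standard; see \cite{Wu}.

\begin{Lemma}\label{lemma:Poisson}
Let $\zeta$ be a Poisson process with intensity $\Lambda(x)\,dx$, where
$0\leq\Lambda\leq b$, and let $F$ be $g$-Lipschitz. If $t\in\R$ and
$|t|\,\|g\|_\infty\leq1$, then
\[
\E\exp\big(t(F(\zeta)-\E F(\zeta))\big)\leq\exp\big(bt^2\|g\|_2^2\big)\,.
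\]
\end{Lemma}
\begin{proof}
Let $\zeta_s$ be a Poisson process with intensity $s\Lambda\,dx$, for
$0\leq s\leq1$. The function $F_s(\omega)=\E F(\omega+\zeta_{1-s})$ is
$g$-Lipschitz. Put $D_x=F_s(\zeta_s+\delta_x)-F_s(\zeta_s)$. Then
\[
\frac d{ds}\,\E\,e^{tF_s(\zeta_s)}
=\E\Big[e^{tF_s(\zeta_s)}\int_X\big(e^{tD_x}-1-tD_x\big)\Lambda(x)\,dx\Big]
\leq bt^2\|g\|_2^2\;\E\,e^{tF_s(\zeta_s)}\,,
\]
because $e^y-1-y\leq y^2$ for $|y|\leq1$. Integrate from $s=0$ to $s=1$.
\end{proof}

We now construct the process. Assume that $l\geq2$, and let $\eta_0$ be a
Poisson process of intensity $\iota_0>0$. Fix a large number $T_1$ and set, for
$j\geq1$,
\[
T_{j+1}=T_j^{16d^2}\,,\qquad a_j=T_j^{-1/2}\,,\qquad k_j=k_{T_j}\,,
\]
with the kernels of Theorem \ref{thm:kernel}. Let $\Pi_j$ be a Poisson process
on $X\times[0,2a_j]$ with intensity $dx\,dt$. We take
$\eta_0,\Pi_1,\Pi_2,\dots$ to be independent.

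Suppose that the invariant point process $\eta_{j-1}$, of intensity
$\iota_{j-1}$, has been defined. Its fluctuation as seen by $k_j$ is the
centered field
\begin{equation}\label{eq:u}
u_j(x)=\int_Xk_j(x,y)\,d\eta_{j-1}(y)-\iota_{j-1}\int_Xk_j\,dy\,.
\end{equation}
Let $\overline u_j=\max\{-a_j,\min\{u_j,a_j\}\}$ be its truncation, and put
\begin{equation}\label{eq:Lambda}
Y_j=u_j-\overline u_j\,,\qquad
\Lambda_j=a_j-\overline u_j=a_j-u_j+Y_j\,.
\end{equation}
Then $0\leq\Lambda_j\leq2a_j$. The next layer and the next process are
\[
\zeta_j=\{x\in X:\ (x,t)\in\Pi_j\text{ for some }t\leq\Lambda_j(x)\}\,,
\qquad\eta_j=\eta_{j-1}+\zeta_j\,.
\]
Conditionally on $\eta_{j-1}$, the layer $\zeta_j$ is a Poisson process with
intensity $\Lambda_j\,dx$. Finally, set $\eta=\eta_0+\sum_{j\geq1}\zeta_j$.
This is a subset of a Poisson process of intensity $\iota_0+2\sum a_j$, and
$2\sum a_j\leq4T_1^{-1/2}$. Hence $\eta$ is an invariant point process, and
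$\eta_j(f)\to\eta(f)$ in $L^2$ for every test function $f$.

In the rest of this section the constants depend only on $X$ and $\iota_0$.
The main point is that the truncation error $Y_j$ is negligible.

\begin{Lemma}\label{lemma:error}
If $T_1$ is large enough, then for all $j\geq1$ and all test functions $f$,
\[
\Var\int_XfY_j\,dx\leq CT_j^{-1/2}\|f\|_2^2\,.
\]
\end{Lemma}
\begin{proof}
We first bound the tail of $u_j(o)$. For a test function $g$ put
$N(g)=\|g\|_2+\|g\|_\infty$. Lemma \ref{lemma:Herz} applies to the radial
function $|k_i|$, and $\||k_i|*g\|_\infty\leq\|k_i\|_2\|g\|_2$. By parts (a)
and (b) of Theorem \ref{thm:kernel}, it follows that
\begin{equation}\label{eq:N}
N\big(g+|k_i|*g\big)\leq\big(1+CT_i^{2d^2-1}\big)N(g)\leq T_i^{2d^2}N(g)
\end{equation}
if $T_1$ is large enough.

Write $\Lambda_i[\omega]$ for the function defined by (\ref{eq:u}) and
(\ref{eq:Lambda}) when $\eta_{i-1}$ is replaced by a counting measure
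$\omega$. Write $\zeta_i[\omega]$ for the corresponding layer, cut out of
$\Pi_i$. Starting from
\[
F_{j-1}(\omega)=\int_Xk_j(o,y)\,d\omega(y)-\iota_{j-1}\int_Xk_j\,dy\,,\qquad
g_{j-1}=|k_j|\,,
\]
define for $i=j-1,\dots,1$
\[
F_{i-1}(\omega)=\E F_i\big(\omega+\zeta_i[\omega]\big)\,,\qquad
g_{i-1}=g_i+|k_i|*g_i\,.
\]
Thus $F_{j-1}(\eta_{j-1})=u_j(o)$, the sequence $F_i(\eta_i)$ is a martingale,
and $\E F_0(\eta_0)=0$.

We claim that $F_i$ is $g_i$-Lipschitz. This is clear for $i=j-1$. Assume it
for some $i\geq1$. Truncation is a contraction, so
\[
\big|\Lambda_i[\omega+\delta_x](y)-\Lambda_i[\omega](y)\big|\leq|k_i(x,y)|\,.
\]
The two layers $\zeta_i[\omega+\delta_x]$ and $\zeta_i[\omega]$ are cut out of
the same process $\Pi_i$. Their symmetric difference therefore has intensity
at most $|k_i(x,y)|\,dy$, and
\[
|F_{i-1}(\omega+\delta_x)-F_{i-1}(\omega)|
\leq g_i(x)+\int_X|k_i(x,y)|\,g_i(y)\,dy=g_{i-1}(x)\,.
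\]
As $k_i$ has compact support, $F_{i-1}$ still depends only on a bounded set.
This proves the claim.

We have $g_i\leq g_0$ for all $i$. By (\ref{eq:N}) and the choice of the $T_i$,
\[
N(g_0)\leq N(k_j)\prod_{i<j}T_i^{2d^2}\leq CT_j^{-1}\,T_j^{1/4}=:s_j\,.
\]
Apply Lemma \ref{lemma:Poisson} with $t=\pm1/s_j$, successively to the layers
$\zeta_{j-1},\dots,\zeta_1$, each conditionally on the preceding ones, and
then to $\eta_0$. This yields
\[
\E\exp\big(\pm u_j(o)/s_j\big)\leq\exp\Big(\iota_0+2\sum_ia_i\Big)\leq C\,.
\]
So $\mathbb P(|u_j(o)|>t)\leq Ce^{-t/s_j}$ for all $t>0$. Since
$|Y_j|=(|u_j|-a_j)_+$, we obtain
\[
\E\,Y_j(o)^2\leq Cs_j^2e^{-a_j/s_j}\leq C\exp\big(-cT_j^{1/4}\big)\,.
\]

By induction on $j$, the value $Y_j(x)$ is determined by the points of
$\eta_0,\Pi_1,\dots,\Pi_{j-1}$ lying over the ball of radius
$\sum_{i\leq j}|W|T_i^{2d}\leq2|W|T_j^{2d}$ about $x$. Hence Lemma
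\ref{lemma:finiterange} applies with $R=4|W|T_j^{2d}$. It gives the required
inequality with the constant $CT_j^{4d^2}\exp(-cT_j^{1/4})\leq CT_j^{-1/2}$.
\end{proof}

\begin{Thm}\label{thm:existence}
Let $X$ have rank $l\geq2$. Let $\eta_0$ be a Poisson process on $X$ of
intensity $\iota_0>0$, and let $\eps>0$. There is an invariant point process
$\eta\supset\eta_0$, of intensity at most $\iota_0+\eps$, such that
\[
\Var\eta(B_r)\leq C\,r^{-\kappa}|B_r|\quad\text{for all }r\geq1\,,\qquad
\kappa=\frac1{64d^2(2d+1)}\,.
\]
Here $C$ depends only on $X$, $\iota_0$ and $\eps$.
\end{Thm}
\begin{proof}
Take the process constructed above, with $T_1$ so large that Lemma
\ref{lemma:error} holds and $4T_1^{-1/2}\leq\eps$. Put $A_jf=f-k_j*f$. The
operators $A_j$ preserve the test functions and commute with each other. They
are contractions for the $L^2$-norm, because $0\leq\widehat k_j\leq1$.

Let $f$ be a test function. By (\ref{eq:u}) and the symmetry of $k_j$, the
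integral $\int fu_j\,dx$ differs from $\eta_{j-1}(k_j*f)$ by a deterministic
constant. Hence (\ref{eq:Lambda}) gives
\[
\eta_j(f)=\eta_{j-1}(A_jf)+\int_XfY_j\,dx
+\Big(\zeta_j(f)-\int_Xf\Lambda_j\,dx\Big)+\text{constant}\,.
\]
The term in parentheses has variance
$\E\int f^2\Lambda_j\,dx\leq2a_j\|f\|_2^2$. Write
$[f]_j=(\Var\eta_j(f))^{1/2}$. The triangle inequality and Lemma
\ref{lemma:error} yield
\[
[f]_j\leq[A_jf]_{j-1}+CT_j^{-1/4}\|f\|_2\,.
\]
Since $[f]_0=\iota_0^{1/2}\|f\|_2$, iteration gives
\begin{equation}\label{eq:iterate}
[f]_n\leq\iota_0^{1/2}\|A_1\cdots A_nf\|_2
+C\sum_{i=1}^nT_i^{-1/4}\|A_{i+1}\cdots A_nf\|_2\,.
\end{equation}
In particular $\Var\eta(f)\leq C\|f\|_2^2$, which settles the radii
$1\leq r\leq T_1^{4d+2}$.

Now fix $j\leq n$. The first term of (\ref{eq:iterate}) and the terms with
$i<j$ contain the factor $A_j$. The remaining terms add up to at most
$CT_j^{-1/4}\|f\|_2$. Letting $n\to\infty$, we obtain
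\[
\Var\eta(f)\leq C\|A_jf\|_2^2+CT_j^{-1/2}\|f\|_2^2\qquad
\text{for every }j\geq1\,.
\]
Given $r\geq T_1^{4d+2}$, choose $j$ with
$T_j^{4d+2}\leq r<T_{j+1}^{4d+2}$. By Theorem \ref{thm:kernel}(c),
\[
\Var\eta(B_r)\leq CT_j^{-1/2}|B_r|\,.
\]
Finally, $r<T_j^{16d^2(4d+2)}$ implies $T_j^{-1/2}<r^{-\kappa}$.
\end{proof}

\begin{Rem}
In Euclidean space, hyperuniform subsets of a Poisson process were constructed
by Klatt, Last and Yogeshwaran \cite{KLY}. They match the points to a lattice,
which is already hyperuniform, whereas our construction does not start from a
hyperuniform process. Biasing new random choices linearly against the
accumulated error is a known device in discrepancy theory, used for instance in
the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS}.
\end{Rem}

\section{Lower bounds and lattice points}

In this section $l\geq1$, and $\eta$ is an arbitrary invariant point process,
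with intensity $\iota$ and spectral measure $\sigma$. The constants may depend
on $\eta$. We first show that, at small scales, $\eta$ fluctuates like a
Poisson process.

\begin{Lemma}\label{lemma:small}
There is $\eps\in(0,1]$ such that
\[
\tfrac12\,\iota\,\|f\|_2^2\leq\Var\eta(f)\leq2\iota\,\|f\|_2^2
\]
for all bounded measurable radial $f:X\to\C$ supported in $B_\eps$.
\end{Lemma}
\begin{proof}
We have
\[
\Var\eta(f)=\iota\|f\|_2^2
+\E\sum_{\substack{x,y\in\eta\\x\neq y}}f(x)\overline{f(y)}
-\iota^2\Big|\int_Xf\,dx\Big|^2\,.
\]
The last term is at most $\iota^2|B_\eps|\,\|f\|_2^2$ in absolute value. By
invariance, the middle term does not change if $f$ is replaced by the translate
$f(z,\cdot)$. We average over $z\in B_1$. As $G$ is unimodular,
$\int_X|f(z,x)f(z,y)|\,dz\leq\|f\|_2^2$. So the middle term is bounded in
absolute value by
\[
\frac{\|f\|_2^2}{|B_1|}\;
\E\,\#\big\{(x,y)\in(\eta\cap B_2)^2:\
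0<\operatorname{dist}(x,y)\leq2\eps\big\}\,.
\]
The number of these pairs is at most $\eta(B_2)^2$, and it vanishes for small
$\eps$. By dominated convergence its expectation tends to $0$ with $\eps$.
\end{proof}

The next proposition is a local Weyl law for $\sigma$. Its proof adapts the
method used by Duistermaat, Kolk and Varadarajan \cite{DKV} for compact
quotients.

\begin{Prop}\label{prop:Weyl}
There are $R\geq1$ and $t_0,c>0$ such that
\[
\sigma\big(\{\la\in\fa:\ |\la-te|\leq R\}\big)\geq c\,t^{d-l}
\qquad\text{for all }t\geq t_0\,.
\]
\end{Prop}
\begin{proof}
Let $\eps$ be as in Lemma \ref{lemma:small}, and let $s\geq1$. By
(\ref{eq:integral}), if $a=c/s$ with $c\leq\eps$ small enough, then
$|\varphi_\la-1|\leq1/2$ on $B_a$ for all $\la\in\fa_\C$ with $|\la|\leq s$.
Theorem \ref{thm:Bartlett} and Lemma \ref{lemma:small}, applied to
$\chi_a/|B_a|$, give
\begin{equation}\label{eq:global}
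\sigma\big(\{\la\in\fa_\C:\ |\la|\leq s\}\big)\leq Cs^d\,.
\end{equation}

Put $h(\la)=\psi(\eps\la)$. For every $n$ we have
$|h(\la)|\leq C_n(1+|\la|)^{-n}$ when $|\Im\la|\leq|\rho|$. For $\mu\in\fa$,
the Paley--Wiener theorem provides a radial function $f_\mu$, supported in
$B_\eps$, with
\[
\widehat f_\mu(\la)=\sum_{w\in W}h(w\la-\mu)\,.
\]
This transform is nonnegative on $\fa$, and exceeds $1/2$ on the unit ball of
$\fa$ about $\mu$. The Plancherel formula and (\ref{eq:c}) show that
$\|f_\mu\|_2^2\leq C(1+|\mu|)^{d-l}$, and that
$\|f_{te}\|_2^2\geq ct^{d-l}$ for large $t$. So the upper bound of Lemma
\ref{lemma:small} gives
\begin{equation}\label{eq:local}
\sigma\big(\{\la\in\fa:\ |\la-\mu|\leq1\}\big)\leq C(1+|\mu|)^{d-l}\,,
\qquad\mu\in\fa\,.
\end{equation}
The lower bound of the same lemma and the $W$-invariance of $\sigma$ give
\begin{equation}\label{eq:total}
\int|h(\la-te)|^2\,d\sigma(\la)\geq
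|W|^{-2}\int|\widehat f_{te}|^2\,d\sigma\geq ct^{d-l}\,.
\end{equation}

If $\la\notin\fa$ and $\varphi_\la$ is positive definite, then
$|\la-te|\geq c(t+|\la|)$ for large $t$, by (\ref{eq:nontempered}) and the
regularity of $e$. By (\ref{eq:global}) and the decay of $h$, these points
contribute $O(1/t)$ to the left-hand side of (\ref{eq:total}). By
(\ref{eq:local}), the points $\la\in\fa$ with $|\la-te|>R$ contribute at most
$Ct^{d-l}/R$. For $R$ and $t$ large, the remaining points therefore contribute
at least $ct^{d-l}/2$. Since $0\leq h\leq1$ on $\fa$, the proposition follows.
\end{proof}

\begin{Thm}\label{thm:lower}
For every invariant point process $\eta$ on $X$ there is $c>0$ such that, for
all sufficiently large $r$,
\[
\int_r^{r+1}\Var\eta(B_s)\,ds\geq
\begin{cases}
c\,|B_r|&\text{if }l=1\,,\\[2pt]
c\,r^{-1/2}|B_r|&\text{if }l\geq2\,.
\end{cases}
\]
\end{Thm}
\begin{proof}
Take $R$ from Proposition \ref{prop:Weyl}. For large $t$ the set
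\[
Q_t=\{\tau e+\la^\perp\in\fa:\ t\leq\tau\leq2t,\ |\la^\perp|\leq R\}
\]
contains at least $ct$ disjoint balls of radius $R$ centered on $\R e$. Hence
$\sigma(Q_t)\geq ct^{d-l+1}$.

If $l\geq2$, choose $t=r^{1/2}$. If $l=1$, then $\la^\perp=0$, and we choose
for $t$ a large constant. In both cases every $\la\in Q_t$ satisfies the
assumptions of Proposition \ref{prop:meansquare} once $r$ is large. By Theorem
\ref{thm:Bartlett},
\[
\int_r^{r+1}\Var\eta(B_s)\,ds
\geq\int_{Q_t}\int_r^{r+1}|\widehat\chi_s(\la)|^2\,ds\,d\sigma(\la)
\geq c\,t^{-l}\,r^{l-1}e^{2|\rho|r}\,.
\]
The right-hand side is a constant multiple of $V_r$ when $l=1$, and of
$r^{-1/2}V_r$ when $l\geq2$.
\end{proof}

For real hyperbolic spaces, the failure of hyperuniformity contained in Theorem
\ref{thm:lower} is the result of \cite{BB1}, where general random measures are
also treated. Theorems \ref{thm:existence} and \ref{thm:lower} together give
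the following characterization.

\begin{Cor}\label{cor:iff}
A Riemannian symmetric space of the noncompact type carries a hyperuniform
invariant point process if and only if its rank is at least two.
\end{Cor}

We next apply Theorem \ref{thm:lower} to lattice orbits.

\begin{Cor}\label{cor:lattice}
Let $\Gamma\subset G$ be a torsion-free cocompact lattice, and put
$N(x,s)=\#\{\gamma\in\Gamma:\operatorname{dist}(x,\gamma o)\leq s\}$. There is
$c>0$ such that, for every sufficiently large $r$, some $s\in[r,r+1]$ and some
$x\in X$ satisfy
\[
\Big|N(x,s)-\frac{|B_s|}{\operatorname{vol}(\Gamma\backslash X)}\Big|
\geq c\,s^{-1/4}|B_s|^{1/2}\,.
\]
In rank one the factor $s^{-1/4}$ can be omitted.
\end{Cor}
\begin{proof}
Let $\Gamma g$ be uniformly distributed in $\Gamma\backslash G$. Then
$\eta=g^{-1}\Gamma o$ is an invariant point process of intensity
$1/\operatorname{vol}(\Gamma\backslash X)$, and $\eta(B_s)=N(go,s)$. Apply
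Theorem \ref{thm:lower}.
\end{proof}

We close with a remark on the optimal rate. For $l\geq2$, let $\kappa(X)$ be
the supremum of the numbers $\kappa$ for which some invariant point process
satisfies $\Var\eta(B_r)=O(r^{-\kappa}|B_r|)$. We have proved that
\[
\frac1{64d^2(2d+1)}\leq\kappa(X)\leq\frac12\,.
\]
We made no attempt to optimize the lower bound, and the exact value of
$\kappa(X)$ remains open.

\end{document}
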